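\documentclass[oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[]{geometry}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\nf}{\mathrm{nf}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\nF}{\overline{F}}

\begin{document}

\title{3-free Artin groups are automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Artin group without relations of length 3 is automatic, with normal forms that are geodesic in the standard generators. The same holds whenever no three generators have relations of lengths $2$, $3$ and $n$ with $3\le n<\infty$. The normal forms are the least words for a shortlex order in which a finite automaton reorders the alphabet after each letter, and we show that in general no fixed order of the alphabet works.
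\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

An Artin group $A$ is specified by a finite set of generators $S$ and a label $m_{s,t}=m_{t,s}\in\{2,3,\dots,\infty\}$ for any two distinct $s,t\in S$. Each finite label gives a relation $sts\cdots=tst\cdots$ with $m_{s,t}$ letters on each side. Ever since Thurston showed that braid groups are automatic \cite{Ep}, it has been asked whether all Artin groups are. Automaticity is much stronger than a solution of the word problem: it provides normal forms that finite automata can recognize and multiply, a quadratic-time algorithm and a quadratic isoperimetric inequality. A solution of the word problem for all Artin groups has recently been announced in \cite{OAI}, by categorical methods and with no bound on the complexity. The question of automaticity remains open.

\medskip

The following are the main families for which an automatic structure is known:

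\begin{itemize}
\item spherical-type Artin groups \cite{Ep,Ch}, right-angled Artin groups \cite{VW,HM} and, more generally, FC-type Artin groups \cite{HO21};
\item large-type Artin groups \cite{Pe,BM,HR12} and their two generalizations, the sufficiently large \cite{HR13} and the almost large \cite{HO20} Artin groups;
\item cyclic-type Artin groups and certain groups assembled from them \cite{HH}.
\end{itemize}

\medskip

An Artin group is \emph{3-free} if none of its labels equals $3$. Blasco-Garc\'ia, Cumplido and Morris-Wright \cite{BCM} solved the word problem for these groups in quadratic time by extending the rewriting method of Holt and Rees \cite{HR12,HR13}. The five authors later extended it to all diagrams without $A_3$ or $B_3$ subdiagrams \cite{BCHMR}. Holt and Rees had obtained automatic structures from their method, but, as explained in the introduction of \cite{BCM}, the extension loses the fellow traveler property because a single rewriting step can contain unboundedly many commutations. Here we settle the question left open there.

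\begin{theorem}\label{thm:3free}
Every 3-free Artin group is automatic. In particular, every even Artin group is automatic.
\end{theorem}

Our proof needs only the following condition on the labels.
\begin{equation}
\text{No three generators have labels $2$, $3$ and $n$ with $3\le n<\infty$.}\tag{$\star$}
\end{equation}
This condition holds for 3-free, right-angled, large and sufficiently large Artin groups, and it puts no bound on the dimension. For instance, take $k\geq 4$ generators in a row, with label $4$ between consecutive generators and label $2$ otherwise. This group is 3-free and belongs to none of the families listed above. Theorem~\ref{thm:3free} is a special case of the next statement, which is made precise in the Main Theorem of Section~\ref{sec:main}.

\begin{theorem}\label{thm:star}
Every Artin group satisfying $(\star)$ has an automatic structure over its standard generators whose language is prefix-closed, consists of geodesic words, and contains exactly one word for each element.
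\end{theorem}

\begin{corollary}\label{cor:main}
An Artin group satisfying $(\star)$ has at most quadratic Dehn function, and its growth series with respect to the standard generators is rational. The normal form of a word can be computed in quadratic time.
\end{corollary}

The structures of Holt and Rees consist of shortlex least words. The obstacle met in \cite{BCM} is a real one, in the sense that shortlex words cannot be used for 3-free groups.

\begin{theorem}\label{thm:negative}
There is a 3-free Artin group on four generators which is not shortlex automatic for any ordering of the standard generators and their inverses. This group has no biautomatic structure consisting of geodesic words in the standard generators.
\end{theorem}

The new ingredient is to let the order of the alphabet vary. While writing a geodesic we keep a list of the generators that remain to be tried, which we call an \emph{agenda}, and we update it as in a depth-first search. The update rule is chosen so that, once the normal forms of two adjacent elements have separated, they cross each dihedral piece of the strip between them without interruption, and continue from the same agenda afterwards.

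The comparison of two normal forms follows the exchange argument for Coxeter groups \cite{DS,BH} and its version for Artin groups \cite{HR12}. Offering generators from a list is in the spirit of Reading's sorting words \cite{Re}. We also need the fact that two-generator moves connect all geodesic words for an element. For our groups this is known from \cite{BCM,BCHMR}. Since we require some refinements of it, we give a short independent proof, modeled on the reduction lemma of Garside \cite{Ga} and Brieskorn--Saito \cite{BS}. Apart from general facts on automatic groups, the only result that we use without proof is the description of geodesics in dihedral Artin groups by Mairesse and Math\'eus \cite{MM}.

We do not prove that all Artin groups are automatic, and Section~\ref{sec:why} shows where the argument stops. Nor do we prove that 3-free Artin groups are biautomatic. By Theorem~\ref{thm:negative}, that would require normal forms of another kind.

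\medskip

Section~\ref{sec:background} fixes notation and collects the facts about geodesics. Section~\ref{sec:agendas} introduces agendas, normal forms and ladders. In Section~\ref{sec:main} we deduce the theorems above, assuming two key propositions. These are proved in Section~\ref{sec:props}, and the technical lemmas in Section~\ref{sec:lemmas}.

\section{Background}\label{sec:background}

\subsection{Words and moves}

We assume that $|S|\ge 2$. The elements of $\Al=S\cup S^{-1}$ are called \emph{letters}, and the \emph{name} of the letter $a=s^{\pm1}$ is $\bar a=s$. For letters with distinct names we write $m_{a,b}=m_{\bar a,\bar b}$. Distinct generators $s,t$ are \emph{neighbors} if $m_{s,t}\ge3$, the value $\infty$ included. We denote by $M$ the largest finite label, or $2$ if there is none.

The length of a word $w$ is $|w|$. A \emph{syllable} of $w$ is a maximal subword of the form $a^k$, with $a$ a letter and $k\geq1$. For $x\in A$ we write $|x|$ for the word length, and $d$ for the word metric. All relators have even length, so $|ax|=|x|\pm1$ for every letter $a$. If $u$ is a word, $u\preceq x$ means that some geodesic word for $x$ begins with $u$. The set of \emph{first letters} of $x$ and the set of their names are
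\[
F(x)=\{a\in\Al : a\preceq x\},\qquad \nF(x)=\{\bar a: a\in F(x)\}.
\]

A \emph{pair} is a subset $T\subseteq S$ with two elements, and a \emph{$T$-word} is a word whose letters have their names in $T$. We write $D_T$ for the abstract two-generator (or \emph{dihedral}) Artin group on $T$, and $u=_Tv$ if the $T$-words $u$ and $v$ are equal in $D_T$. A \emph{geodesic $T$-word} is one that is geodesic in $D_T$. An element $y\in A$ is \emph{$T$-free} if $\nF(y)\cap T=\emptyset$.

\begin{definition}
A \emph{move} replaces a subword $u$ that is a $T$-word, for some pair $T$, by a $T$-word $v$ with $|v|=|u|$ and $v=_Tu$. We write $w\sim w'$ if the words $w$ and $w'$ are connected by moves. A word $w$ is \emph{reduced} if no word $w'\sim w$ has a subword $aa^{-1}$ with $a\in\Al$.
\end{definition}

Subwords of reduced words are reduced. A reduced $T$-word is a geodesic $T$-word, since a shorter representative could be padded with factors $aa^{-1}$ to the original length.

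\subsection{Dihedral Artin groups}

Let $T=\{s,t\}$ and $m=m_{s,t}$. For $m=2$ the group $D_T$ is $\mathbb Z^2$, and for $m=\infty$ it is free. Suppose that $3\le m<\infty$. Let $\Delta$ be the element $sts\cdots$ of length $m$. Conjugation by $\Delta$ permutes $T$, so $\Delta^{-1}w\Delta=_T\delta(w)$ for a letter-by-letter substitution $\delta$. For a $T$-word $w$, let $p(w)$ be the largest $k\le m$ such that $w$ has a subword $sts\cdots$ or $tst\cdots$ of length $k$. Define $n(w)$ in the same way with $s^{-1}$ and $t^{-1}$.

\begin{proposition}[\cite{MM}]\label{prop:MM}
Let $3\le m<\infty$. A freely reduced $T$-word $w$ is geodesic if and only if $p(w)+n(w)\le m$. If $p(w)+n(w)<m$, then $w$ is the only geodesic $T$-word for its element.
\end{proposition}

Note that $w$ has at least $p(w)+n(w)$ syllables.

\begin{lemma}\label{lem:dihedral}
Let $m$ be arbitrary, and let $u=_Tv$ be geodesic $T$-words whose first letters $a$ and $b$ are different. Then $\bar a\ne\bar b$, the label $m$ is finite, and both words have at least $m$ syllables.
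\end{lemma}

\begin{proof}
This is clear for $m=2$ and $m=\infty$. Otherwise, $au$ is freely reduced and has the same values of $p$ and $n$ as $u$. So it is geodesic, which excludes $b=a^{-1}$. Since $u\ne v$, both words have $p+n=m$.
\end{proof}

The next lemma is a form of the $\tau$-move of Holt and Rees \cite{HR12}.

\begin{lemma}\label{lem:cell}
Let $3\le m<\infty$. Let $u,u'$ be nonempty $T$-words of the same length and let $r,r_1$ be letters named in $T$. Suppose that $ur_1=_Tru'$, and that $ur_1$ and $r^{-1}u$ are geodesic. Then:
\begin{enumerate}
\item each of $u$ and $u'$ is the only geodesic $T$-word for its element, and has at least $m-1$ syllables;
\item every vertex of the path labeled $u'$ that starts at $r$ is within distance $m$ of a vertex of the path labeled $u$ that starts at $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The word $z=r^{-1}ur_1$ is freely reduced and is not geodesic, because $z=_Tu'$. Deleting either end letter makes it geodesic, and lowers $p+n$ by at most one. Hence $p(z)+n(z)=m+1$, and each of these deletions lowers $p+n$ by exactly one.

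Inverting both generators if necessary, assume that $r\in T$. Then $z$ begins with a negative alternating word $N$ of length $n(z)$, and has no other negative alternating subword of that length. If $r_1$ were negative, $N$ would also end $z$, giving $z=N$ and $p(z)+n(z)\le m$. So $r_1$ is positive, and $z=N\eta P$ with $P$ a positive alternating word of length $p(z)$. Moreover $p(u)+n(u)=m-1$, which proves (1) for $u$. The hypotheses are preserved when we exchange $u$ with $u'$ and invert $r$ and $r_1$, so (1) holds for $u'$ as well.

Write $N=_TN'\Delta^{-1}$ and $P=_T\Delta P'$, where $|N'|=m-|N|$ and $|P'|=m-|P|$. The word $N'\delta(\eta)P'$ represents the same element as $z$ and has length $|z|-2$, so it is the word $u'$. After translating by $r^{-1}$, we must show that each prefix of $u'$ is within distance $m$ of a nonempty proper prefix of $z$. For a prefix $\eta_1$ of $\eta$ we have $N'\delta(\eta_1)=_TN\eta_1\Delta$. The remaining prefixes of $u'$ are within distance $m-1$ of $1$ or of $z$, and hence within distance $m$ of $r^{-1}$ or of $r^{-1}u$.
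\end{proof}

\subsection{Geodesics under condition $(\star)$}

The following proposition, proved in Section~\ref{sec:reduced}, contains all that we need about geodesics in $A$. Part (1) is known from \cite{BCM,BCHMR}. For large-type groups, compare part (2) with the longest two-generator divisors of \cite{CHR}.

\begin{proposition}\label{prop:geodesics}
Suppose that $A$ satisfies $(\star)$, and let $x\in A$.
\begin{enumerate}
\item A word is geodesic if and only if it is reduced. Two geodesic words $w,w'$ represent the same element if and only if $w\sim w'$.
\item For each pair $T$, the map $D_T\to A$ is injective and preserves length. There is a unique factorization $x=uy$ with $u\in D_T$ and $y$ $T$-free. It satisfies $|x|=|u|+|y|$, and a letter named in $T$ lies in $F(x)$ if and only if it begins a geodesic $T$-word for $u$.
\item If $a,b\in F(x)$ are different, then $\bar a\ne\bar b$ and $m_{a,b}<\infty$.
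\item If $a\in F(x)$ and $m_{a,c}=2$, then $c\in F(x)$ if and only if $c\in F(a^{-1}x)$.
\item If $a^ib\preceq x$, where $i\ge1$ and $\bar b$ is a neighbor of $\bar a$, then $\nF(x)$ contains no neighbor of $\bar a$ other than possibly $\bar b$.
\end{enumerate}
\end{proposition}

We call the factorization in (2) the \emph{$T$-splitting} of $x$. From now on $A$ satisfies $(\star)$, except in Section~\ref{sec:why}.

\subsection{Automatic structures}

Let $w[i]$ be the element represented by the prefix of $w$ of length $\min(i,|w|)$. Two words $v,w$ \emph{$K$-fellow travel} if $d(v[i],w[i])\le K$ for all $i$. Let $L\subseteq\Al^*$ be a regular language that maps onto $A$. By \cite[Theorem 2.3.5]{Ep}, $L$ is the language of an \emph{automatic structure} if and only if there is a constant $K$ such that any two words of $L$ representing elements at distance at most $1$ $K$-fellow travel. The structure is \emph{biautomatic} if $K$ can be chosen so that, in addition, $d(g\,v[i],w[i])\le K$ for all $i$ whenever $v,w\in L$, $g\in\Al$ and $gv=w$ in $A$.

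\section{Agendas and Ladders}\label{sec:agendas}

A geodesic word for $x$ is produced by repeatedly choosing a first letter and removing it. The shortlex word always takes the least available letter. We will take the available letter whose name comes first in a list that changes as we go. Fix a total order on $S$.

\begin{definition}\label{def:agenda}
An \emph{agenda} is a list of distinct generators, each of which carries a \emph{tag} in $S$. We write $s_t$ for the entry $s$ with tag $t$, and omit tags that play no role. The \emph{initial agenda} $q_0$ lists all of $S$ in the fixed order, each generator being its own tag.

Suppose that $s$ occurs in the agenda $q$, and write $q=q^-\,s_t\,q^+$. \emph{Reading} $s$ produces the agenda
\[
q\cdot s=s_t\;N\;q^+ .
\]
Here $N$ lists the neighbors of $s$ that do not occur in $q^+$, all with tag $s$, in the following order:
\begin{enumerate}
\item the generator $t$, if it is one of these neighbors and $m_{s,t}<\infty$;
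\item the other neighbors $c$ with $m_{s,c}<\infty$, in the fixed order;
\item the neighbors $c$ with $m_{s,c}=\infty$, in the fixed order.
\end{enumerate}
\end{definition}

There are finitely many agendas. Since every neighbor of $s$ occurs after $s$ in $q\cdot s$, we have $(q\cdot s)\cdot s=q\cdot s$. Two features of the rule will matter. A neighbor of $s$ that is still waiting in $q^+$ keeps its place and its tag. And the generator that put $s$ on the list is tried again before the other neighbors.

\begin{definition}\label{def:nf}
An agenda $q$ \emph{covers} $x\in A$ if every element of $\nF(x)$ occurs in $q$. In that case we define a geodesic word $\nf_q(x)$ for $x$ by induction on $|x|$. It is empty if $x=1$. Otherwise, let $a$ be the letter of $F(x)$ whose name comes first in $q$, and put
\[
\nf_q(x)=a\;\nf_{q\cdot\bar a}(a^{-1}x).
\]
The \emph{normal form} of $x$ is $\nf(x)=\nf_{q_0}(x)$.
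\end{definition}

The letter $a$ is well defined by Proposition~\ref{prop:geodesics}(3). We also have to check that $q\cdot \bar a$ covers $a^{-1}x$. Let $c\in F(a^{-1}x)$. If $\bar c$ is $\bar a$ or a neighbor of $\bar a$, it occurs in $q\cdot\bar a$ by construction. Otherwise $c\in F(x)$ by Proposition~\ref{prop:geodesics}(4), so $\bar c$ occurs after $\bar a$ in $q$ and is still present in $q\cdot\bar a$.

\begin{remark}\label{rem:discard}
The agenda $q\cdot s$ does not depend on the part of $q$ before $s$. So if $q=q'q''$ covers $x$ and no element of $\nF(x)$ occurs in $q'$, then $\nf_q(x)=\nf_{q''}(x)$.
\end{remark}

We now describe the situation in which the normal forms of two adjacent elements separate. Observe that $F(x)\subseteq F(xg)$ whenever $g$ is a letter with $|xg|=|x|+1$.

\begin{definition}
Let $g$ and $r$ be letters and $x\in A$. We say that $(r,x)$ is a \emph{$g$-ladder} if $|xg|=|x|+1$ and $r\in F(xg)\setminus F(x)$. Its \emph{other side} is the element $x'=r^{-1}xg$.
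\end{definition}

Equivalently, $|x'|=|x|$ and $|xg|=|r^{-1}x|=|x|+1$. The notion is therefore symmetric: $(r^{-1},x')$ is a $g^{-1}$-ladder whose other side is $x$. The next lemma, proved in Section~\ref{sec:ladderproof}, says that any first letter of $x$ leads to a further rung of the ladder, across either a commuting square or a piece of a dihedral subgroup.

\begin{lemma}\label{lem:ladder}
Let $(r,x)$ be a $g$-ladder with other side $x'$. Then $\nF(x)=\nF(x')$, and this set does not contain $\bar r$. For each $a\in F(x)$ the label $m=m_{a,r}$ is finite, and the following hold.
\begin{enumerate}
\item If $m=2$, then $a\in F(x')$ and $(r,a^{-1}x)$ is a $g$-ladder with other side $a^{-1}x'$.
\item If $m\ge3$, let $T=\{\bar a,\bar r\}$ and let $x=uy$ and $x'=u'y'$ be the $T$-splittings, with $u$ and $u'$ written as geodesic $T$-words. Then there is a letter $r_1$ named in $T$ such that $u,u',r,r_1$ satisfy the hypotheses of Lemma~\ref{lem:cell}, and $(r_1,y)$ is a $g$-ladder with other side $y'$.
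\item In case (2), both $u$ and $u'$ begin with a letter named $\bar a$. Let $z$ be obtained from $x$ by removing the first syllable of $u$, or from $x'$ by removing the first syllable of $u'$. Then $\bar r$ is the only neighbor of $\bar a$ in $\nF(z)$.
\end{enumerate}
\end{lemma}

\begin{example}\label{ex:main}
Let $a,b,c\in S$ with $m_{a,b}=m_{b,c}=4$ and $m_{a,c}=2$. For $n\ge1$ put
\[
x_n=(a^{-1}b^{-1}a^n)(c^nbc),\qquad y_n=(a^nb^{-1}a^{-1})(cbc^n).
\]
Since $bab$ commutes with $a$ and $bcb$ commutes with $c$,
\begin{equation}\label{eq:example}
b^{-1}x_nb=(bab)^{-1}\,a^nc^n\,(bcb)=y_n .
\end{equation}
Consider the words obtained from $x_n$ by shuffling $a^n$ with $c^n$, together with the word $y_n$ and the word obtained from it by exchanging $a^{-1}$ with $c$. In all of them, every $\{a,b\}$-subword and every $\{b,c\}$-subword is freely reduced and has at most three syllables. By Proposition~\ref{prop:MM}, the only moves that apply are commutations. So, by Proposition~\ref{prop:geodesics}(1), these are exactly the geodesic words for $x_n$ and $y_n$. It follows that $(b,x_n)$ is a $b$-ladder with other side $y_n$.

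Suppose that the fixed order begins $b<c<a$. The shortlex words for $x_n$ and $x_nb$ begin with $a^{-1}b^{-1}c^n$ and $ba^n$, and they drift apart. By contrast, after $a^{-1}b^{-1}$ our agenda begins $b_a\,a_b$, so $a$ is tried before $c$. We obtain
\[
\nf(x_n)=(a^{-1}b^{-1}a^n)(c^nbc),\qquad \nf(x_nb)=b\,(a^nb^{-1}a^{-1})(cbc^n).
\]
\end{example}

\section{Main Results}\label{sec:main}

\begin{definition}
We let $L=\{\nf(x):x\in A\}$ be the set of normal forms.
\end{definition}

\begin{maintheorem}
Let $A$ be an Artin group satisfying $(\star)$. Then $L$ is a regular, prefix-closed set of geodesic words that maps bijectively onto $A$. For every $x\in A$ and $g\in\Al$, the words $\nf(x)$ and $\nf(xg)$ $2M$-fellow travel. Hence $A$ is automatic.
\end{maintheorem}

The proof rests on two propositions from Section~\ref{sec:props}.

\medskip

\noindent\textbf{Proposition \ref{prop:fellow}.} For every $x\in A$ and $g\in\Al$, the words $\nf(x)$ and $\nf(xg)$ $2M$-fellow travel.

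\medskip

\noindent\textbf{Proposition \ref{prop:regular}.} The language $L$ is prefix-closed and regular.

\begin{proof}[Proof of the Main Theorem]
By construction $L$ contains exactly one word for each element of $A$, and this word is geodesic. The two propositions give the remaining properties, and \cite[Theorem 2.3.5]{Ep} shows that $L$ is the language of an automatic structure.
\end{proof}

Theorems~\ref{thm:3free} and \ref{thm:star} follow at once.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In an automatic group, a representative in the language can be computed in quadratic time, and a quadratic isoperimetric inequality holds \cite[Theorems 2.3.10 and 2.3.12]{Ep}. The growth series of $A$ is the generating function that counts the words of $L$ by length, and this is rational because $L$ is regular.
\end{proof}

\subsection{Why not shortlex?}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
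Let $S=\{a,b,c,d\}$, with
\[
m_{a,b}=m_{b,c}=m_{c,d}=m_{d,a}=4,\qquad m_{a,c}=m_{b,d}=2 .
\]
All labels are even, so the exponent sum in $c$ is a homomorphism $e\colon A\to\mathbb Z$, and the distance between $x$ and $y$ is at least $|e(x)-e(y)|$.

Take any order on $\Al$. The symmetries of the square and the inversion of all generators are automorphisms of $A$ that permute $\Al$. Using them, we may assume that $b$ is the least letter and that $c<a$. By Example~\ref{ex:main}, the shortlex words for $x_n$ and $x_nb$ have the prefixes $a^{-1}b^{-1}c^{n-1}$ and $ba^n$ of length $n+1$. These are at distance at least $n-1$, so the fellow traveler property fails.

Now suppose that $A$ has a biautomatic structure consisting of geodesic words over $\Al$, with constant $K$. Let $w$ be a word of this structure that represents $a^nc^n$. Every geodesic word for $y_n$ begins with $a^n$. By \eqref{eq:example}, we pass from $y_n$ to $a^nc^n$ by multiplying by three letters on each side, so $w[n]$ is within distance $6K$ of $bab\,a^n$. Exchanging $a$ and $c$, we see that $w[n]$ is also within distance $6K$ of $bcb\,c^n$. Applying $e$ gives $n+1\le 12K$ for all $n$, a contradiction.
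\end{proof}

\subsection{Why condition $(\star)$?}\label{sec:why}

Condition $(\star)$ is used in Lemma~\ref{lem:trap}, which gives Proposition~\ref{prop:geodesics}(5), and once more in Proposition~\ref{prop:ladderfollow}. It is exactly the condition under which Proposition~\ref{prop:geodesics}(5) holds.

\begin{example}
Suppose that $m_{a,b}=3$, $m_{a,c}=2$ and $3\le m_{b,c}<\infty$. Let $x=ba\Delta$, where $\Delta$ is the alternating product of length $m_{b,c}$ in $b$ and $c$. Positive words are geodesic, and
\[
x=bab\cdots=aba\cdots,\qquad x=bac\cdots=bca\cdots .
\]
So $bc\preceq x$ and $a\in F(x)$, although $a$ and $c$ are different neighbors of $b$.
\end{example}

In such a group a third generator can become available in the middle of a dihedral piece of a ladder, and our agenda no longer forces the piece to be crossed without interruption.

\section{Proof of key propositions}\label{sec:props}

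We first show that the two sides of a ladder stay close when they are read from the same agenda.

\begin{proposition}\label{prop:ladderfollow}
Let $(r,x)$ be a $g$-ladder with other side $x'$. Let $q$ be an agenda that covers $x$ and does not contain $\bar r$. Then $q$ covers $x'$, and every vertex of the path labeled $\nf_q(x')$ that starts at $r$ is within distance $M$ of a vertex of the path labeled $\nf_q(x)$ that starts at $1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ladder} we have $\nF(x)=\nF(x')$, so $q$ covers $x'$. We use induction on $|x|$. The initial vertices are at distance $1$, which settles the case $x=1$. Suppose that $x\ne1$. The first letters of the two words have the same name $s$. Let $a$ be the first letter of $\nf_q(x)$, and put $t=\bar r$ and $m=m_{s,t}<\infty$.

\medskip
\noindent\underline{If $m=2$:} By Lemma~\ref{lem:ladder}(1) and Proposition~\ref{prop:geodesics}(3), both words begin with $a$. Since $t$ is not a neighbor of $s$, it does not occur in $q\cdot s$. We apply the induction hypothesis to the ladder $(r,a^{-1}x)$ and the agenda $q\cdot s$, and translate by $a$, using $ar=ra$.

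\medskip
\noindent\underline{If $m\ge3$:} Let $T=\{s,t\}$, and take $x=uy$, $x'=u'y'$ and $r_1$ from Lemma~\ref{lem:ladder}(2). We will find an agenda $q^*$, containing neither $s$ nor $t$, such that
\begin{equation}\label{eq:atomic}
\nf_q(x)=u\;\nf_{q^*}(y)\qquad\text{and}\qquad \nf_q(x')=u'\;\nf_{q^*}(y').
\end{equation}
This suffices. Indeed, Lemma~\ref{lem:cell}(2) deals with the vertices along $u'$. For the remaining vertices we apply the induction hypothesis to the ladder $(r_1,y)$ and the agenda $q^*$, and translate by $u$, using $ur_1=ru'$.

To define $q^*$, we read $s$, $t$ and $s$ in turn. Let $q^+$ be the part of $q$ after $s$. As $t$ is a neighbor of $s$ that does not occur in $q$,
\[
q_1=q\cdot s=s\;B\;t_s\;C\;q^+,
\]
where $B\,t_s\,C$ lists the neighbors of $s$ that are not in $q^+$. The tag of $t$ is $s$ and $m$ is finite, so
\[
q_2=q_1\cdot t=t_s\;s_t\;E\;C\;q^+,
\]
where $E$ lists the neighbors of $t$, other than $s$, that are not in $Cq^+$. In the same way,
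\[
q_3=q_2\cdot s=s_t\;t_s\;B'\;E\;C\;q^+,
\]
where $B'$ lists the members of $B$ that are not neighbors of $t$. Put $q^*=B'ECq^+$. This agenda contains neither $s$ nor $t$, and contains all their other neighbors. Hence any further reading of $s$ or $t$ produces one of the two agendas $s_t\,t_s\,q^*$ and $t_s\,s_t\,q^*$.

If $m=3$, then $q_2$ is already of this form. To see this, let $c$ be a member of $B$. It precedes $t$ in $q_1$, so $3\le m_{s,c}<\infty$ by the order in Definition~\ref{def:agenda}. Condition $(\star)$ then gives $m_{t,c}\ne2$. Thus $B'$ is empty and $q_2=t_s\,s_t\,q^*$.

We now follow the computation of $\nf_q(x)$. By Lemma~\ref{lem:cell}(1), $u$ is the only geodesic $T$-word for its element, and therefore so is each of its suffixes. By Proposition~\ref{prop:geodesics}(2), if $v$ is a nonempty suffix of $u$, then the first letter of $v$ is the only letter of $F(vy)$ named in $T$.

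After the first letter the agenda is $q_1$, which begins with $s$ and is unchanged by reading $s$. So the whole first syllable of $u$ is written. At this point $s$ is not the name of a first letter of the remaining element. By Lemma~\ref{lem:ladder}(3), neither is any member of $B$, whereas $t$ is. So the next letter written is the next letter of $u$, and the agenda becomes $q_2$. From then on $s$ and $t$ are the first two entries of the agenda, so the rest of $u$ is written without interruption.

By Lemma~\ref{lem:cell}(1), either $u$ has at least three syllables, or it has two and $m=3$. In both cases the agenda after $u$ is $s_t\,t_s\,q^*$ or $t_s\,s_t\,q^*$. Since $y$ is $T$-free, Remark~\ref{rem:discard} gives the first equality in \eqref{eq:atomic}. The same reasoning applies to $x'=u'y'$, and $q^*$ depends only on $q$, $s$ and $t$. This gives the second equality.
\end{proof}

\begin{proposition}\label{prop:fellow}
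For every $x\in A$ and $g\in\Al$, the words $\nf(x)$ and $\nf(xg)$ $2M$-fellow travel.
\end{proposition}

\begin{proof}
Exchanging $x$ and $xg$ if necessary, assume that $|xg|=|x|+1$. We prove the following claim by induction on $|x|$: if $q$ covers $xg$, and hence $x$, then every vertex of the path $\nf_q(xg)$ is within distance $M$ of a vertex of the path $\nf_q(x)$.

Let $r$ be the first letter of $\nf_q(xg)$. If $r\in F(x)$, then $r$ is also the first letter of $\nf_q(x)$, because $F(x)\subseteq F(xg)$. We then apply the induction hypothesis to $r^{-1}x$ and $q\cdot\bar r$.

Otherwise $(r,x)$ is a $g$-ladder. Let $x'$ be its other side, and write $q=q^-\,\bar r\,q^+$. By the choice of $r$, no element of $\nF(x)$ occurs in $q^-$. So Lemma~\ref{lem:ladder} shows that all of $\nF(x)=\nF(x')$ occurs in $q^+$. Now $q\cdot\bar r=\bar r\,N\,q^+$, and the entries of an agenda are distinct. By Remark~\ref{rem:discard},
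\[
\nf_q(x)=\nf_{q^+}(x),\qquad \nf_q(xg)=r\;\nf_{q^+}(x').
\]
Since $\bar r$ does not occur in $q^+$, the claim follows from Proposition~\ref{prop:ladderfollow}.

Finally, let $w=\nf(x)$ and $w'=\nf(xg)$. For each $i\le|w'|$ the claim gives $j\le|w|$ with $d(w'[i],w[j])\le M$. Both words are geodesic, so $|i-j|\le M$, and therefore $d(w'[i],w[i])\le2M$. For $i>|w'|$ this distance is $1$.
\end{proof}

The proof of regularity adapts the usual argument for shortlex structures \cite[Section 2.5]{Ep}.

\begin{proposition}\label{prop:regular}
The language $L$ is prefix-closed and regular.
\end{proposition}

\begin{proof}
Let $V$ be the set of words whose names can be read in succession starting from $q_0$, each name occurring in the current agenda. For $w\in V$, let $q_0\cdot w$ be the final agenda. There are finitely many agendas, so $V$ is regular. It is prefix-closed and contains $L$.

For $w\in V$ and any word $v$, write $v<w$ in either of the following cases:
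\begin{itemize}
\item $|v|<|w|$;
\item $|v|=|w|$, $v=zbv'$ and $w=zaw'$, where $a,b$ are letters and $\bar b$ occurs strictly before $\bar a$ in $q_0\cdot z$.
\end{itemize}
By Definition~\ref{def:nf}, no word $v<\nf(x)$ represents $x$. Conversely, if $w\in V$ represents $x$ and $w\ne\nf(x)$, then $\nf(x)<w$. This is clear if $w$ is not geodesic. If it is, consider the first place where the two words differ. The two letters there are first letters of the same element, so they have different names, and $\nf(x)$ uses the earlier one.

Thus a word $w\in V$ lies in $L$ if and only if no word $v<w$ represents the same element. If $v<w$ and $wa\in V$, then $va<wa$. Hence $L$ is prefix-closed.

Let $R$ be the set of $w\in V$ for which some $v<w$ represents the same element as $w$ and $(2M+1)$-fellow travels with it. The set $R$ is regular. Indeed, a nondeterministic automaton reading $w$ can guess $v$ letter by letter, padded at the end. It stores the current agenda, the outcome of the comparison so far, and the element $w[i]^{-1}v[i]$, which must stay in the ball of radius $2M+1$ and end at the identity.

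No word of $L$ has a prefix in $R$. If $w\in V\setminus L$, let $w_1g$ be its shortest prefix that is not in $L$, where $g$ is a letter. Then $w_1\in L$. The normal form $v$ of the element $w_1g$ satisfies $v<w_1g$. By Proposition~\ref{prop:fellow} it $2M$-fellow travels with $w_1$, and so it $(2M+1)$-fellow travels with $w_1g$. Hence $w_1g\in R$. We conclude that $L=V\setminus R\Al^*$, which is regular.
\end{proof}

\section{Proof of technical lemmas}\label{sec:lemmas}

\subsection{Reduced words}\label{sec:reduced}

In this subsection we prove Proposition~\ref{prop:geodesics}, using only Lemma~\ref{lem:dihedral}. Until the last proof we work with words and moves, and make no use of the group $A$.

For words $u$ and $w$, write $u\preceq w$ if $w\sim uy$ for some word $y$. A word $y$ is \emph{$T$-free} if there is no letter $a\preceq y$ named in $T$. A \emph{$T$-splitting} of $w$ is an equivalence $w\sim uy$ in which $u$ is a $T$-word and $y$ is $T$-free. Every word has one: bring letters named in $T$ to the front for as long as possible.

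We will prove the following statement $(\mathrm P_n)$ by induction on $n$. It concerns all letters $a,b$ and all words $w,w'$ of length less than $n$.

\begin{itemize}
\item[(P1)] If $w$ is reduced and $a^{-1}\not\preceq w$, then $aw$ is reduced.
\item[(P2)] If $aw$ is reduced and $aw\sim aw'$, then $w\sim w'$.
\item[(P3)] If $aw$ is reduced, $aw\sim bw'$ and $a\ne b$, then $T=\{\bar a,\bar b\}$ is a pair, and there are $T$-words $u,u'$ and a word $y$ such that $w\sim uy$, $w'\sim u'y$ and $au=_Tbu'$.
\end{itemize}

By (P2), common prefixes can be cancelled from equivalent reduced words of length at most $n$. We will do so without comment.

\begin{lemma}\label{lem:consequences}
Assume $(\mathrm P_n)$. Let $w$ be a reduced word with $|w|\le n$, and let $T$ be a pair.
\begin{enumerate}
\item If $a\preceq w$ and $b\preceq w$ are different letters, then $\bar a\ne\bar b$ and $m_{a,b}<\infty$. Moreover, there is a geodesic $\{\bar a,\bar b\}$-word $au\preceq w$ with at least $m_{a,b}$ syllables.
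\item If $w\sim vy$, and $c\preceq w$ is a letter with $m_{a,c}=2$ for every letter $a$ of $v$, then $c\preceq y$.
\item If $w\sim uy$ and $w\sim u'y'$ are $T$-splittings, then $u=_Tu'$ and $y\sim y'$. Every letter $a\preceq w$ named in $T$ begins a geodesic $T$-word equal to $u$ in $D_T$.
\item If $u$ is a geodesic $T$-word, $y$ is reduced and $T$-free, and $|uy|\le n$, then $uy$ is reduced.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The words $au$ and $bu'$ given by (P3) are reduced, hence geodesic, and Lemma~\ref{lem:dihedral} applies.

(2) It is enough to treat the case where $v$ is a single letter $a$. By (P3), $y\sim uz$, where $au$ and some word $cu'$ are geodesic words for the same element of $\mathbb Z^2$. So $u$ contains the letter $c$, and $c\preceq y$.

(3) We use induction on $|w|$. If one of $u,u'$ is empty, then $w$ is $T$-free and both are empty. Otherwise write $u=au_1$ and $u'=bu_1'$. If $a=b$, we cancel this letter. If $a\ne b$, then (P3) gives $u_1y\sim vz$ and $u_1'y'\sim v'z$ with $av=_Tbv'$. Take a $T$-splitting $z\sim v''z'$. By induction $u_1=_Tvv''$, $u_1'=_Tv'v''$ and $y\sim z'\sim y'$. Hence $u=_Tu'$. For the last assertion, write $w\sim aw_1$ and take a $T$-splitting of $w_1$.

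(4) We use induction on $|u|$. Let $u=au_1$, so that $u_1y$ is reduced. As $au_1$ is geodesic, (3) shows that $a^{-1}\not\preceq u_1y$. Now apply (P1).
\end{proof}

\begin{lemma}\label{lem:trap}
Assume $(\mathrm P_n)$. Let $a,b$ be letters and $t\in S$, where $\bar b$ and $t$ are different neighbors of $\bar a$. Let $w$ be a reduced word with $|w|\le n$ and $a^ib\preceq w$ for some $i\ge0$.
\begin{enumerate}
\item If $i\ge1$, there is no letter $c\preceq w$ named $t$.
\item There is no word $u\preceq w$ such that $au$ is a geodesic $\{\bar a,t\}$-word with at least $m_{\bar a,t}$ syllables.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|w|$, for all choices of $a,b,t,i$ at once.

(1) Suppose that $c$ exists. By Lemma~\ref{lem:consequences}(1) there is a geodesic $\{\bar a,t\}$-word $au\preceq w$ with at least $m_{\bar a,t}$ syllables. Write $w\sim ay$. Then $a^{i-1}b\preceq y$ and $u\preceq y$, contradicting (2) for the shorter word $y$.

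(2) We now know (1) for all words of length at most $|w|$. Suppose that $u$ exists. Then $au$ has at least three syllables, so
\[
u=a^k\,c^l\,e^h\,u',\qquad k\ge0,\quad \bar c=t,\quad \bar e=\bar a,
\]
where $c^l$ and $e^h$ are the second and third syllables of $au$. Write $w\sim a^{\min(i,k)}y$.

If $i>k$, then $a^{i-k}b\preceq y$ and $c\preceq y$. If $i<k$, then $a^{k-i}c\preceq y$ and $b\preceq y$. Both cases contradict (1). So $i=k$, and we have $b\preceq y$ and $c^le^hu'\preceq y$. If $\bar b$ is a neighbor of $t$, then $c^le\preceq y$ and $b\preceq y$ contradict (1) again.

It remains to treat the case $m_{\bar b,t}=2$. Write $y\sim c^lz$. Then $e^hu'\preceq z$, and $b\preceq z$ by Lemma~\ref{lem:consequences}(2). Lemma~\ref{lem:consequences}(1) shows that $m_{a,b}$ is finite, so $(\star)$ gives $m_{\bar a,t}\ge4$. Thus $au$ has a fourth syllable, and $u'$ begins with a letter $c'$ named $t$. Now $e^hc'\preceq z$ and $b\preceq z$ contradict (1).
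\end{proof}

\begin{lemma}\label{lem:Pn}
The statement $(\mathrm P_n)$ holds for every $n$.
\end{lemma}

\begin{proof}
The statement $(\mathrm P_0)$ is empty. Assume $(\mathrm P_n)$. Call a word $aw$, with $a$ a letter, \emph{good} if $w$ is reduced of length $n$ and $a^{-1}\not\preceq w$. If $aw$ is good, $\bar a\in T$ and $u\preceq w$ is a $T$-word, then $au$ is a geodesic $T$-word. Indeed, $u$ is geodesic, and if $au$ were not, one move would make $u$ begin with $a^{-1}$.

For good words, write $aw\approx bw'$ if there are a pair $T$ containing $\bar a$ and $\bar b$, $T$-words $u,u'$ and a word $y$ with
\[
w\sim uy,\qquad w'\sim u'y,\qquad au=_Tbu'.
\]
This relation is reflexive and symmetric. By splitting $y$, we can always arrange that $y$ is $T$-free. If $\bar a=\bar b$, then Lemma~\ref{lem:dihedral} shows that $aw\approx bw'$ holds exactly when $a=b$ and $w\sim w'$.

\medskip
\noindent\textbf{Claim 1.} \emph{If $aw$ is good and $bw'$ is obtained from it by one move, then $bw'$ is good and $aw\approx bw'$.}

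This is clear if the move takes place inside $w$. Otherwise $w=uy$ and $w'=u'y$, with $au=_Tbu'$. Take a $T$-splitting $y\sim vz$. The word $auv$ is geodesic, and hence so is $bu'v$. By Lemma~\ref{lem:consequences}(4), $w'\sim u'vz$ is reduced, and by Lemma~\ref{lem:consequences}(3), $b^{-1}\not\preceq w'$.

\medskip
\noindent\textbf{Claim 2.} \emph{The relation $\approx$ is transitive.}

Let $aw\approx bx\approx cw'$. The conclusion $aw\approx cw'$ is immediate if $\bar a=\bar b$ or $\bar b=\bar c$. If $\bar a=\bar c\ne\bar b$, both relations use the same pair $T$, and the conclusion follows from the uniqueness of the $T$-splitting of $x$. So assume that the three names are different. We have
\[
w\sim uy,\quad x\sim u_1y,\quad au=_{\{\bar a,\bar b\}}bu_1,
\qquad\qquad
w'\sim vy',\quad x\sim v_1y',\quad cv=_{\{\bar b,\bar c\}}bv_1 .
\]
By Lemma~\ref{lem:dihedral}, the geodesic words $bu_1$ and $bv_1$ have at least $m_{a,b}$ and $m_{b,c}$ syllables respectively. In particular $u_1=b^ie^ju_2$, where $i\ge0$, $\bar e=\bar a$, and $e^j$ is the second syllable of $bu_1$.

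If $\bar a$ and $\bar c$ were both neighbors of $\bar b$, then $b^ie\preceq x$ and $v_1\preceq x$ would contradict Lemma~\ref{lem:trap}(2). So, by symmetry, we may assume that $m_{b,c}=2$. Then $v_1\sim cv_2$ and $v\sim bv_2$ for some word $v_2$. With $x'=v_2y'$ we get
\[
x\sim cx',\qquad w'\sim bx'.
\]

\noindent\underline{If $m_{a,c}=2$:} Lemma~\ref{lem:consequences}(2) gives $y\sim cz$. Then $x\sim cu_1z$, so $x'\sim u_1z$. Hence $w\sim c\,uz$ and $w'\sim bu_1z\sim a\,uz$. Since $a$ and $c$ commute, $aw\approx cw'$.

\smallskip
\noindent\underline{If $m_{a,c}\ge3$ and $m_{a,b}=2$:} As above, there is a word $x''$ with $x\sim ax''$ and $w\sim bx''$. By (P3) applied to $ax''\sim cx'$, there are $\{\bar a,\bar c\}$-words $f,f'$ and a word $z$ with $x''\sim fz$, $x'\sim f'z$ and $af=_{\{\bar a,\bar c\}}cf'$. Since $b$ commutes with $a$ and $c$, we get $w\sim f\,bz$ and $w'\sim f'\,bz$. So $aw\approx cw'$.

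\smallskip
\noindent\underline{If $m_{a,c}\ge3$ and $m_{a,b}\ge3$:} The word $bu_1$ has a third syllable, so $u_2$ begins with a letter $b'$ named $\bar b$. Put $z=e^ju_2y$, so that $x\sim b^iz$. Then $e^jb'\preceq z$, and $c\preceq z$ by Lemma~\ref{lem:consequences}(2). This contradicts Lemma~\ref{lem:trap}(1), so this case does not occur.

\medskip

By the two claims, if $aw$ is good and $aw\sim bw'$, then $bw'$ is good and $aw\approx bw'$. Good words are freely reduced, so they are reduced. This is (P1) for $|w|=n$. Conversely, every reduced word of length $n+1$ is good, so (P2) and (P3) follow as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:geodesics}]
We use van der Waerden's method of letting the group act on its reduced words. Let $\mathcal R$ be the set of $\sim$-classes $[w]$ of reduced words. For a pair $T$, let $\mathcal R_T\subseteq\mathcal R$ consist of the classes of $T$-free words. By Lemma~\ref{lem:consequences}(3) and (4), there is a bijection $D_T\times\mathcal R_T\to\mathcal R$ that sends $(u,[y])$ to $[uy]$, where $u$ is written as any geodesic $T$-word. Let $D_T$ act on $\mathcal R$ by left multiplication on the first factor.

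In this action a letter $a$ sends $[w]$ to $[w']$ if $w\sim a^{-1}w'$, and to $[aw]$ if $a^{-1}\not\preceq w$. This description does not involve $T$. Each defining relation of $A$ holds in some $D_T$, so we obtain an action of $A$ on $\mathcal R$.

The element represented by a reduced word $w$ sends the class of the empty word to $[w]$. The element represented by an arbitrary word $v$ sends it to a class of words of length at most $|v|$. Therefore reduced words are geodesic, and reduced words that represent the same element are equivalent. Geodesic words are clearly reduced, and moves do not change the element. This proves (1).

By (1), the relation $\preceq$ and the notion of being $T$-free mean the same for a reduced word and for the element it represents. Part (2) now follows from Lemma~\ref{lem:consequences}(3) and (4), part (3) from Lemma~\ref{lem:consequences}(1), and part (5) from Lemma~\ref{lem:trap}(1). In part (4), one implication is Lemma~\ref{lem:consequences}(2) and the other is a single commutation.
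\end{proof}

\subsection{Ladders}\label{sec:ladderproof}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
By definition $r\notin F(x)$. Since $F(x)\cup\{r\}\subseteq F(xg)$, Proposition~\ref{prop:geodesics}(3) shows that $r^{-1}\notin F(x)$ and that $m_{a,r}$ is finite for every $a\in F(x)$. So $\bar r\notin\nF(x)$, and by the symmetry of ladders $\bar r\notin\nF(x')$.

For the rest we use induction on $|x|$, for all letters $g$ at once. If $x=1$, then $x'=1$ and there is nothing to prove. Otherwise let $a\in F(x)$.

\medskip
\noindent\underline{If $m=2$:} We apply Proposition~\ref{prop:geodesics}(4) three times. From $a,r\in F(xg)$ we get $a\in F(x')$ and $r\in F(a^{-1}xg)$. From $r\notin F(x)$ we get $r\notin F(a^{-1}x)$. Also $|a^{-1}xg|=|a^{-1}x|+1$. So $(r,a^{-1}x)$ is a $g$-ladder, and its other side is $r^{-1}a^{-1}xg=a^{-1}x'$. This proves (1).

\medskip
\noindent\underline{If $m\ge3$:} Let $x=uy$ be the $T$-splitting. The word $u$ is not empty, and $|yg|=|y|+1$. If $yg$ were $T$-free, then $xg=u\cdot yg$ would be the $T$-splitting of $xg$. The letter $r\in F(xg)$ would then begin a geodesic $T$-word for $u$, contrary to $r\notin F(x)$. So there is a letter $r_1\in F(yg)$ named in $T$, and $(r_1,y)$ is a $g$-ladder because $y$ is $T$-free.

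By induction, the other side $y'=r_1^{-1}yg$ of this ladder satisfies $\nF(y')=\nF(y)$, so it is $T$-free. Hence $xg=(ur_1)\,y'$ is the $T$-splitting of $xg$, and comparing lengths shows that $ur_1$ is geodesic. Since $r\in F(xg)$, we have $ur_1=_Tru'$ for a geodesic $T$-word $u'$ with $|u'|=|u|$. Then $x'=u'y'$ is the $T$-splitting of $x'$. Finally, $r^{-1}u$ is geodesic because $r\notin F(x)$. This proves (2).

Neither $u$ nor $u'$ begins with a letter named $\bar r$, so both begin with a letter named $\bar a$. By Lemma~\ref{lem:cell}(1), $u$ has a second syllable. So if $a^k$ is its first syllable and $z=a^{-k}x$, then $\bar r\in\nF(z)$. Suppose that $c\in F(z)$, where $\bar c\ne\bar r$ is a neighbor of $\bar a$. Then $a^kc\preceq xg$ and $r\in F(xg)$, which contradicts Proposition~\ref{prop:geodesics}(5). The same argument applies to the $g^{-1}$-ladder $(r^{-1},x')$. This proves (3).

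\medskip

In both cases we found that $\bar a\in\nF(x')$, so $\nF(x)\subseteq\nF(x')$. We used the induction hypothesis only for shorter ladders, so the argument applies equally to $(r^{-1},x')$ and gives the opposite inclusion.
\end{proof}

\end{document}
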